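\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\hr}{\hat{\rho}}
\newcommand{\hV}{\hat{V}}
\newcommand{\ve}{\varepsilon}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\Erf}{Erf}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Partial density functions without symmetry}
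\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(L,h)\to(X,\omega)$ be a polarized K\"ahler manifold of dimension $n$, and let $\hr_{tk}$ be the density function of the holomorphic sections of $L^k$ vanishing to order at least $tk$ along a submanifold $Y$. We assume neither symmetry nor real analyticity. For all small $t$, and more generally whenever the forbidden region is smoothly foliated by holomorphic discs, we prove complete pointwise and distributional expansions of $\hr_{tk}$. The coefficient of $k^{n-1}$ is the toric one of Pokorny and Singer plus a non-local curvature term. For all $t$ below the Seshadri constant we obtain the optimal rate of convergence in $L^1$, and we prove the error-function law at almost every point of almost every interface. An example shows that in this larger range the coefficient of $k^{n-1}$ need not exist.
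\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Density functions and the forbidden region}
Let $X$ be a compact connected complex manifold of dimension $n$, and let $L\to X$ be a holomorphic line bundle with a smooth metric $h=e^{-\phi}$ such that $\omega=i\partial\db\phi$ is K\"ahler. Write $g$ for the Riemannian metric, $\Box=\phi^{i\bar j}\partial_i\partial_{\bar j}$ for half its Laplacian, and $s_g=\tr_\omega\Ric$ for the scalar curvature. Integrals over subsets of $X$ are taken against $\omega^n/n!$ unless another measure is shown.

The density function $\rho_k$ of $V_k=H^0(X,L^k)$ is the sum of the pointwise squared norms of an orthonormal basis. It has a complete expansion
\begin{equation}\label{tyz}
\rho_k\sim\Big(\frac{k}{2\pi}\Big)^n\Big(1+\frac{s_g}{2k}+\cdots\Big).
\end{equation}

Fix a connected complex submanifold $Y\subset X$ of codimension $q\ge1$. Let $\hV_{tk}\subset V_k$ consist of the sections vanishing to order at least $tk$ along $Y$. Its density function $\hr_{tk}$ is the \emph{partial density function}. When $X$, $h$ and $Y$ are toric, Pokorny and Singer \cite[Theorem 1.1]{PS} expanded $\hr_{tk}$ as a distribution and computed the coefficient of $k^{n-1}$. They asked what happens for general data \cite[Remark 2]{PS}. That question is the subject of this paper.

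We first need a substitute for the moment map. Let $d_Y$ be the distance to $Y$, and put
\begin{gather*}
u_t=\sup\{u\le0:\ \omega+i\partial\db u\ge0,\ u\le t\log d_Y^2+O(1)\},\qquad
H(x)=\sup\{t\ge0: u_t(x)=0\},\\
U_t=\{H<t\},\qquad S_t=\{H=t\},\qquad D_t=\{H>t\}.
\end{gather*}
The set $U_t$ is the \emph{forbidden region}. Let $\tX$ be the blow-up of $X$ along $Y$, let $E$ be the exceptional divisor, and let $\sigma$ be the canonical section of $\mathcal O(E)$, measured in a fixed smooth metric. The Seshadri constant $\ve(Y)$ is the supremum of the $t$ for which $L-tE$ is ample. For $t<\ve(Y)$ the function $\min(H,t)$ is Lipschitz, but it need not be smooth.

\begin{dfn}\label{regular}
An open interval $I\subset(0,\ve(Y))$ is \emph{regular} if the following hold.
\begin{itemize}
\item $H$ is smooth and has no critical point on $M=H^{-1}(I)$.
\item $u_t-t\log|\sigma|^2$ is smooth up to the boundary on $Z=\{(x,t)\in\tX\times I:H(x)\le t\}$.
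\item $Z$ is a smooth bundle of closed discs $\{|w|\le1\}$ with base and zero section $E\times I$. Each fibre, or \emph{leaf}, is embedded in some $\tX\times\{t\}$, holomorphically in $w$. Its tangent line is the kernel of $\omega_t$, the smooth extension across $E$ of $\omega+i\partial\db u_t$.
\end{itemize}
\end{dfn}

By work of Ross and Witt Nystr\"om, \emph{there is always a regular interval $(0,\Lambda)$ with $\Lambda>0$}. For toric data one can take $\Lambda=\ve(Y)$, and $H$ is then the moment map used in \cite{PS}. See Proposition~\ref{exist}.

Each point of $M$ is a boundary point $w_0$ of exactly one leaf. We define a function on $M$ by sweeping the Ricci form of that leaf out to its boundary:
\begin{equation}\label{beta}
\beta(w_0)=\frac1{2\pi}\int_{|w|\le1}\frac{1-|w|^2}{|w-w_0|^2}\,\Ric(\omega).
\end{equation}
Let $d\sigma_t$ be the Leray measure on $S_t$, so that $d\sigma_t\,dH=\omega^n/n!$, and put $\Erf(\xi)=(2\pi)^{-1/2}\int_{-\infty}^\xi e^{-y^2/2}dy$.

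\begin{thm}\label{main}
Let $I$ be a regular interval, for instance $(0,\Lambda)$. The following hold as $k\to\infty$ with $tk\in\bZ$, uniformly for $t$ in compact subsets of $I$.

\emph{(i)} We have $\hr_{tk}=O(k^{-\infty})$ on compact subsets of $U_t$, and $\hr_{tk}=\rho_k+O(k^{-\infty})$ on compact subsets of $D_t$. Put $\xi=\sqrt{2k}\,(H-t)/|dH|_g$. There are polynomials $Q_m(x,\xi)$ in $\xi$, with coefficients smooth in $x\in M$, such that for every $N$
\begin{equation}\label{pointwise}
\frac{\hr_{tk}}{\rho_k}=\Erf(\xi)+e^{-\xi^2/2}\sum_{m=1}^{N-1}k^{-m/2}Q_m(x,\xi)+O(k^{-N/2}),
\end{equation}
uniformly on compact subsets of $M$.

\emph{(ii)} For $f\in C^\infty(X)$, the pairing $\langle\hr_{tk},f\rangle$ has a complete expansion in the powers $k^{n},k^{n-1},\dots$. The coefficients are distributions depending smoothly on $t$, and each remainder is controlled by a $C^{N'}$-norm of $f$. The expansion begins
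\begin{equation}\label{distr}
\langle\hr_{tk},f\rangle=\Big(\frac k{2\pi}\Big)^n\Big(\int_{D_t}f+\frac1{2k}\Big(\int_{D_t}s_gf+\langle\hat a_t,f\rangle\Big)+O(k^{-2})\Big),
\end{equation}
where
\begin{equation}\label{ahat}
\langle\hat a_t,f\rangle=\int_{S_t}f\,d\sigma_t-\frac12\frac d{dt}\int_{S_t}f|dH|_g^2\,d\sigma_t+\int_{S_t}(\beta+\Box H-q)f\,d\sigma_t .
\end{equation}
\end{thm}

For toric data the last integral vanishes (Remark~\ref{toric}), and \eqref{ahat} becomes the formula of \cite{PS}. In general it depends on the curvature throughout the forbidden region.

\subsection{The whole Seshadri range}
One would like \eqref{distr} to hold for every $t<\ve(Y)$, at least when the forbidden region has smooth boundary. This is false.

\begin{thm}\label{counter}
In every dimension there are $(X,L,h,Y)$, an integer $t\in(0,\ve(Y))$ and a function $f\in C^\infty(X)$ such that $\partial U_t$ is a real-analytic hypersurface and
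\[
k^{1-n}\Big(\langle\hr_{tk},f\rangle-\Big(\frac k{2\pi}\Big)^n\int_{D_t}f\Big)
\]
has no limit as $k\to\infty$.
\end{thm}

The leading behaviour at the interface does survive, with no hypothesis on the data. Call $x$ a \emph{good} point if $H(x)<\ve(Y)$ and, for some $\alpha>0$, the function $H$ has a first-order Taylor expansion at $x$ with remainder $O(d(x,\cdot)^{1+\alpha})$. In the next theorem $tk$ need not be an integer.

\begin{thm}\label{whole}
Let $(X,L,h,Y)$ be arbitrary, and let $c\in(0,\ve(Y))$ be rational.

\emph{(i)} $\big\|\hr_{tk}-(k/2\pi)^n1_{D_t}\big\|_{L^1(X)}\le Ck^{n-1/2}$ for $0\le t\le c$.

\emph{(ii)} $\big\|\int_0^c\big(\hr_{tk}-(k/2\pi)^n1_{D_t}\big)\,dt\big\|_{L^1(X)}\le Ck^{n-1}$.

\emph{(iii)} If $x$ is good, $dH(x)\ne0$ and $d(x_k,x)=O(k^{-1/2})$, then
\[
\sup_{t\ge0}\Big|\frac{\hr_{tk}(x_k)}{\rho_k(x_k)}-\Erf\Big(\frac{\sqrt{2k}\,(H(x_k)-t)}{|dH(x)|_g}\Big)\Big|\longrightarrow0 .
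\]
For almost every $t<\ve(Y)$, the hypotheses on $x$ hold at almost every point of $S_t$, with respect to $(2n-1)$-dimensional Hausdorff measure.
\end{thm}

\begin{rmk}
Theorem~\ref{main} shows that the exponents in (i) and (ii) cannot be improved. We do not know whether $\langle\hr_{tk},f\rangle=(k/2\pi)^n\int_{D_t}f+O(k^{n-1})$ for each individual $t<\ve(Y)$; part (ii) gives this after integration in $t$. We do not treat $t\ge\ve(Y)$, even in the toric case.
\end{rmk}

\subsection{Relation to previous work}
Forbidden regions were found by Shiffman and Zelditch \cite{SZ}. For general data, Berman \cite{Ber} proved convergence of $k^{-n}\hr_{tk}$ and described the behaviour away from the interface; see also \cite{CM}. Expansions at the interface were obtained by Ross and Singer \cite{RS} and by Zelditch and Zhou \cite{ZZ1}, assuming a holomorphic isometric circle action. Molag \cite{Mol} treats polynomial kernels on $\bC^n$ with rotationally symmetric or product weights.

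Without symmetry, the interface results known to us are in one complex dimension. Hedenmalm and Wennman \cite{HW} proved the error-function law for real-analytic weights and simply connected forbidden components. Cronvall and Wennman \cite{CW} proved it at regular edges of planar droplets with several components. Our term $\beta$ is an analogue of the Neumann jump term of Ameur, Hedenmalm and Makarov \cite{AHM}. The oscillation in Theorem~\ref{counter} is of a kind known for planar Coulomb gases with ring-shaped gaps \cite{ACC,AC}. What we add there is an elementary example with everywhere positive curvature.

Let $\cN$ be the self-adjoint operator on $V_k$ that records the order of vanishing along $Y$. Finski \cite{Fin} proved, for general submultiplicative filtrations, that such operators divided by $k$ are Toeplitz operators up to an error $o(1)$. This does not reach the scale of the interface. We show that over a regular interval the error can be made $O(k^{-\infty})$ (Theorem~\ref{toeplitz}), and we give sharp trace estimates in the whole Seshadri range (Proposition~\ref{compare}).

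Several ideas are borrowed. The foliation is due to Ross and Witt Nystr\"om \cite{RW2}. The formal operators of \S\ref{s3} are in the spirit of Fedosov \cite{Fed}. The passage from a Toeplitz operator to its spectral projections through the propagator follows \cite{ZZ2}. The use of positivity of direct images to obtain an operator inequality comes from \cite{B2,BL}.

\subsection{Outline}
Section~\ref{s2} collects the results we quote. In \S\ref{s3} we construct operators that preserve the filtration by vanishing order, by solving $\db$-equations on the leaves. Theorem~\ref{main} is deduced in \S\ref{s4}. Theorems~\ref{whole} and~\ref{counter} are proved in \S\ref{s5} and \S\ref{s6}, which do not depend on \S\S\ref{s3}--\ref{s4}.

\section{Background}\label{s2}

The letters $C$ and $\kappa$ denote positive constants independent of $k$. Let $P_j$ be the orthogonal projection of $V_k$ onto $\hV_j$, and put
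\[
\Pi_j=P_j-P_{j+1},\qquad \cN=\sum_j j\,\Pi_j .
\]

\subsection{Toeplitz operators}
For a bounded function $f$, let $T(f)$ be multiplication by $f$ followed by orthogonal projection onto $V_k$. Let $e_x\in V_k$ be the unit coherent state at $x$. The kernel of an operator $B$ on $V_k$ then satisfies $B(x,x)=\rho_k(x)\langle Be_x,e_x\rangle$. In particular $\hr_j=P_j(x,x)$.

We use three standard facts \cite{MM1,MM2}. The Bergman kernel is bounded by $Ck^ne^{-\kappa\sqrt k\,d(x,y)}$. At scale $k^{-1/2}$ it converges to the Bargmann--Fock kernel. Finally, for smooth $f$ there is a complete expansion in powers of $k^{-1}$,
\begin{equation}\label{berezin}
\langle T(f)e_x,e_x\rangle\sim f(x)+k^{-1}\Box f(x)+\cdots .
\end{equation}

We also use the description of the quantum propagator as a family of Lagrangian states \cite[\S\S2 and 4]{CLF}. Restricted to the diagonal, it says the following. If $G\sim G_0+k^{-1}G_1+\cdots$ is real and smooth, then
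\begin{equation}\label{propagator}
\langle e^{i\theta kT(G)}e_x,e_x\rangle=F(\theta,x)^k\,a(\theta,x,k)+O(k^{-\infty}),
\end{equation}
uniformly for $|\theta|\le\pi$ and together with derivatives in $\theta$. Here $a$ has a complete expansion in powers of $k^{-1}$ in the $C^\infty$ topology. The function $F$ is smooth, $F(0,x)=1$, and $|F(\theta,x)|<1$ unless the time-$\theta$ Hamiltonian flow of $G_0$ fixes $x$.

\begin{lem}\label{gauss}
Let $f$ be real, Lipschitz and differentiable at $x$. Let $d(x_k,x)=O(k^{-1/2})$ and $B=\sqrt k\,(T(f)-f(x_k))$. For each $m$, the number $\langle B^me_{x_k},e_{x_k}\rangle$ tends to the $m$-th moment of the centred Gaussian of variance $\frac12|df(x)|_g^2$. Moreover $|B^me_{x_k}(y)|\le C_mk^{n/2}e^{-\kappa_m\sqrt k\,d(x,y)}$.
\end{lem}

\begin{proof}
Write $B^me_{x_k}$ as an $m$-fold integral of Bergman kernels against the function $\sqrt k\,(f-f(x_k))$, which is $O(1+\sqrt k\,d(x,\cdot))$. The decay of the kernel gives the pointwise bound. It also justifies dominated convergence after rescaling by $\sqrt k$ about $x_k$. The limit is the vacuum moment, in Bargmann--Fock space, of the Toeplitz operator with linear symbol $df(x)=\lambda\cdot z+\bar\lambda\cdot\bar z$. That operator is $\lambda\cdot z+\bar\lambda\cdot\partial_z$, and its vacuum distribution is Gaussian with variance $|\lambda|^2=\frac12|df(x)|_g^2$.
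\end{proof}

\subsection{Envelopes and the geodesic ray}\label{ray}
For $t$ in a compact subset of $(0,\ve(Y))$, the function $u_t-t\log|\sigma|^2$ is uniformly bounded on $\tX$. Thus $he^{-u_t}$ is a bounded semipositive metric on $L-tE$. By \cite{Ber},
\begin{equation}\label{volume}
\Vol\{u_t=0\}=(2\pi)^n(L-tE)^n/n!\qquad(0\le t<\ve(Y)).
\end{equation}
Hence each $S_t$ is a null set, and for $c<\ve(Y)$ the push-forward of the volume by $H$ has bounded density on $[0,c]$.

Fix a rational $c\in(0,\ve(Y))$ and put $H_c=\min(H,c)$. The geodesic ray of the deformation to the normal cone is
\[
\Phi(x,r)=\sup_{0\le t\le c}\big(u_t(x)+tr\big),\qquad r\ge0 .
\]
Regard it as a function of $(x,\zeta)$ with $r=\re\zeta$. It is the largest $\omega$-plurisubharmonic function of $(x,\zeta)$ that is $\le0$ at $r=0$ and is $\le c\log(1+e^rd_Y^2)+O(1)$; see \cite{PhS,RW1}. It is $C^{1,1}$ on $X\times[0,1]$ by \cite[Theorems 1.1 and 1.2]{CTW}.

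Since $u_t(x)$ is concave in $t$, we have $\partial_r\Phi|_{r=0}=H_c$. So $H_c$ is Lipschitz, and
\begin{equation}\label{Phi}
0\le\Phi\le cr,\qquad \Phi\le rH_c+Cr^2\quad(r\le1).
\end{equation}
Minimizing $\Phi-tr$ over $r$ gives
\begin{equation}\label{quadratic}
u_t\le-\kappa(t-H)^2\quad\text{on }U_t,\qquad t\le c .
\end{equation}
If $s\in\hV_{tk}$ has unit norm, then $k^{-1}\log(|s|^2/\max\rho_k)$ competes in the definition of $u_t$. Therefore
\begin{equation}\label{decay}
|s|^2\le\hr_{tk}\le Ck^ne^{ku_t}.
\end{equation}

\begin{lem}\label{horm}
Let $t=j/k$ lie in a fixed compact subset of $(0,\ve(Y))$, let $k$ be large, and let $\nu\in\{0,1\}$. Let $\tilde s$ be a Lipschitz section of $L^k$ over $\tX$ with $|\tilde s|=O(|\sigma|^{j+\nu})$. If $|\db\tilde s|\le\epsilon\,|\sigma|^\nu e^{ku_t/2}$ in a fixed K\"ahler metric on $\tX$, then the distance in $L^2(X)$ from $\tilde s$ to $\hV_{j+\nu}$ is at most $C\epsilon$.
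\end{lem}

\begin{proof}
Regard $\tilde s$ as a bounded section of $k(L-tE)-\nu E$. Give $k-k_0$ copies of $L-tE$ the metric $he^{-u_t}$, and give the other $k_0$ copies a smooth positive metric. For a fixed large $k_0$, H\"ormander's theorem on $\tX$ applies with a uniform constant. It solves $\db v=\db\tilde s$ with $\int_{\tX}|v|^2e^{-ku_t}|\sigma|^{-2\nu}\le C\epsilon^2$. Then $\tilde s-v\in\hV_{j+\nu}$, and $\|v\|\le C\epsilon$ because $u_t\le0$.
\end{proof}

\subsection{Regular intervals}
The next statement is essentially \cite[Theorem 1.10]{RW2}. We indicate how the precise form in Definition~\ref{regular} follows from that paper.

\begin{prop}\label{exist}
There is $\Lambda>0$ such that $(0,\Lambda)$ is regular. For toric data, $(0,\ve(Y))$ is regular.
\end{prop}

\begin{proof}
Blow up $X\times\{|\tau|\le1\}$ along $Y\times\{0\}$, and let $\mathcal Y$ be the proper transform of $Y\times\{|\tau|\le1\}$. Theorems 1.2, 1.4 and 1.6 of \cite{RW2} provide a circle-invariant neighbourhood $\mathcal V$ of $\mathcal Y$, whose central fibre is a star-shaped subset of the normal bundle of $Y$. They also provide a smooth invariant function $\Psi$ on $\mathcal V$, zero on $|\tau|=1$, with these properties.
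\begin{itemize}
\item $\Omega=\omega+i\partial\db\Psi$ is K\"ahler on each fibre, and $\Omega^{n+1}=0$.
\item The leaves of $\ker\Omega$ project isomorphically onto $\{|\tau|\le1\}$.
\item The Hamiltonian $\mu=-\partial\Psi/\partial\log|\tau|^2$ is constant on leaves, vanishes exactly on $\mathcal Y$, and is a proper map to some interval $[0,\Lambda)$.
\end{itemize}
We may assume $\Lambda\le\ve(Y)$.

Off $\mathcal Y$, the function $\mu$ has no critical point on the central fibre. Being constant on leaves, it has none on any fibre. It is therefore strictly monotone in the radial direction of each $\bC^*$-orbit in $\mathcal V\setminus\mathcal Y$. These orbits are the fibres of the natural holomorphic map to $\tX$. By properness, that map identifies $\{\mu=t\}/S^1$ with $\{x\in\tX:\mu(x,1)\le t\}$. So the latter is a disc bundle over $E$, with fibre coordinate $w=\tau$.

Let $u$ be the value of $\Psi+t\log|\tau|^2$ on $\{\mu=t\}$, which is its minimum along each orbit. Then $u$ is negative in the interior and vanishes to second order on the boundary. The function $u-t\log|\sigma|^2$ is smooth in $(x,t)$, because $\tau$ defines the preimage of $E$. By K\"ahler reduction, $\omega+i\partial\db u$ pulls back to $\Omega|_{\{\mu=t\}}$. It is thus semipositive, with kernel tangent to the discs. Extended by zero, $u$ competes for $u_t$, and the maximum principle on the discs gives $u=u_t$. Hence $H=\mu(\cdot,1)$, and $(0,\Lambda)$ is regular.

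For toric data take $\Psi=\phi(\tau^{-1}x)-\phi(x)$, using the $\bC^*$-action that fixes $Y$ with normal weights one. Its moment map has no critical value in $(0,\ve(Y))$, so the listed properties hold with $\Lambda=\ve(Y)$.
\end{proof}

Let $I$ be regular. The function $u_t$ is quasi-plurisubharmonic, non-positive, and zero outside $U_t$. Hence $u_t$ and $du_t$ vanish on $S_t$, and $u_t$ is $C^{1,1}$ across $S_t$. It follows that $\partial_tu_t=0$ on $S_t$. Differentiating $\omega_t^n=0$ shows that $\partial_tu_t$ is harmonic on each leaf away from its centre, where it has the singularity of $\log|\sigma|^2$. Therefore
\begin{equation}\label{green}
\partial_tu_t=\log|w|^2 .
\end{equation}
We write $W=w\,\partial_w$ for the Euler field of the leaves.

\section{Operators preserving the order of vanishing}\label{s3}

Throughout this section $I$ is regular and $\hbar=1/k$. The goal is the following theorem.

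\begin{thm}\label{toeplitz}
Let $\chi\in C_c^\infty(I)$ be real. There is a real symbol $G\sim\chi(H)+\hbar G_1+\hbar^2G_2+\cdots$, compactly supported in $M$, such that
\[
\|\chi(\cN/k)-T(G)\|=O(k^{-\infty}),\qquad 2G_1=\chi'(H)(\beta-q)-\Box\big(\chi(H)\big).
\]
Moreover, the Hamiltonian flow of $H$ on $M$ rotates the boundary of each leaf, with least period $2\pi$.
\end{thm}

\subsection{Formal operators}
Cover $\tX$ by finitely many charts in which $L$ is trivialized. In a chart meeting $E$ we require $E=\{z_1=0\}$, and we put $\delta_1=z_1\partial_1$ and $\delta_i=\partial_i$ for $i>1$. In the other charts we put $\delta_i=\partial_i$. The functions $\eta_i=\delta_i(\phi+u_t)$ are smooth on $Z$. Write $d''=\db+dt\,\partial_t$. At points of $E$ we have
\begin{equation}\label{eta1}
\eta_1=t,\qquad d''\eta_1=dt .
\end{equation}

For a local holomorphic section $s$ of $L^k$ and a multi-index $\alpha$, put
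\[
(y^\alpha s)(z,t)=\big[(\hbar\delta-\eta(z,t))^\alpha s\big](z).
\]
Here $\eta(z,t)$ is held constant while the derivatives are taken. A \emph{formal operator} is a series
\[
A=\sum_{\alpha,l}a_{\alpha,l}\,\hbar^ly^\alpha,\qquad a_{\alpha,l}\in C^\infty(Z).
\]
We give $\hbar^ly^\alpha$ the \emph{weight} $|\alpha|+2l$, and call $a_{0,0}$ the \emph{principal symbol}.

A change of chart or trivialization replaces $\hbar\delta_i-\eta_i$ by a combination of the $\hbar\delta_j-\eta_j$ with holomorphic coefficients, plus a holomorphic function vanishing at the base point $z$. Give such a function weight one, and move all functions to the left. This shows that the filtration by weight is preserved, so formal operators make sense globally on $Z$.

Define
\begin{equation}\label{connection}
d''A=\sum_{\alpha,l}\hbar^l\Big(d''a_{\alpha,l}-\sum_i(\alpha_i+1)\,a_{\alpha+e_i,l}\,d''\eta_i\Big)y^\alpha .
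\end{equation}
For a finite sum $A$ and holomorphic $s$ we have $d''(As)=(d''A)s$. Thus $d''$ is independent of the chart. It lowers weight by at most one. We call $A$ \emph{closed} if $d''A=0$.

For a function $\chi(t)$, we call $A$ \emph{$\chi$-normalized} if its coefficients agree on $E\times I$ with those of $\sum_m\chi^{(m)}(t)\,y_1^m/m!$. This too is independent of the chart. Indeed, $\hbar\delta_1$ is chart-independent modulo $z_1$, and $z_1$ generates a two-sided ideal in the algebra of operators in the $\delta_i$ with holomorphic coefficients.

\begin{lem}\label{local}
In a chart, the principal symbol of a closed operator is holomorphic on the leaves. Conversely, each smooth function $f$ that is holomorphic on the leaves is the principal symbol of a unique closed operator not involving $\hbar$. If $f=\chi(t)$ on $E\times I$, that operator is $\chi$-normalized.
\end{lem}

\begin{proof}
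Let $\mathcal T$ be the involutive bundle spanned by the $\partial_{\bar z_j}$ and $\partial_t$. We claim that the map $\mathcal T\to\bC^n$, $\Theta\mapsto(\Theta\eta_i)_i$, is onto, with kernel spanned by $\partial_{\bar w}$.

Off $E$, the $(0,1)$-vectors are mapped by $\omega_t$ onto the annihilator of $W$. The vector $\partial_t$ is mapped to $\partial\log|w|^2$ by \eqref{green}, and this takes the value $1$ on $W$. On $E$, the span of $\partial_t,\partial_{\bar z_2},\dots,\partial_{\bar z_n}$ is mapped isomorphically, by \eqref{eta1} and because $\omega_t$ is positive on $E$. This proves the claim.

Choose sections $\Theta_i$ of $\mathcal T$ with $\Theta_i\eta_j=\delta_{ij}$. The brackets among the $\Theta_i$ and $\partial_{\bar w}$ annihilate every $\eta_j$, so they are multiples of $\partial_{\bar w}$. Hence the $\Theta_i$ preserve the functions holomorphic on the leaves, and commute on them. By \eqref{connection}, closedness means
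\[
\partial_{\bar w}a_{\alpha,l}=0,\qquad \Theta_ia_{\alpha,l}=(\alpha_i+1)a_{\alpha+e_i,l}.
\]
So $a_{\alpha,0}=\Theta^\alpha f/\alpha!$ is the unique solution. Along $E\times I$ we may take the $\Theta_i$ tangent to $E\times I$, and then $\Theta_it=\delta_{i1}$ by \eqref{eta1}. The last assertion follows.
\end{proof}

\begin{lem}\label{lift}
Let $f\in C^\infty(Z)$ be holomorphic on the leaves and supported over a compact set $J\subset I$. Then $f$ is the principal symbol of a closed operator on all of $Z$, supported over $J$. If $f=\chi(t)$ on $E\times I$, the operator can be chosen $\chi$-normalized.
\end{lem}

\begin{proof}
Let $A_\mu$ be the local operators given by Lemma~\ref{local}. A closed operator with zero principal symbol is divisible by $\hbar$. Suppose inductively that all the differences $A_\mu-A_\nu$ are divisible by $\hbar^m$. The principal symbols $f_{\mu\nu}$ of the quotients form a cocycle of functions holomorphic on the leaves.

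A partition of unity gives $f_{\mu\nu}=f_\mu-f_\nu$ with $f_\mu$ smooth. The leafwise forms $\partial_{\bar w}f_\mu\,d\bar w$ agree on overlaps. The Cauchy transform on the disc, patched by a partition of unity on $E\times I$, gives a primitive of this form that is smooth on $Z$. After subtracting it, the $f_\mu$ are holomorphic on the leaves.

Now subtract from $A_\mu$ the local operator of $f_\mu$, multiplied by $\hbar^m$. The new differences are divisible by $\hbar^{m+1}$, and the process converges formally. It does not enlarge supports in $t$.

In the normalized case the $f_{\mu\nu}$ vanish on $E\times I$. The restrictions of the $f_\mu$ then define a global function on $E\times I$. Extend it to be constant on leaves and subtract it from each $f_\mu$. All the corrections are then $0$-normalized.
\end{proof}

\subsection{The associated Toeplitz operator}
The map $x\mapsto(x,H(x))$ identifies $M$ with $\partial Z$, and there $\eta=\delta\phi$. For a finite sum $A$ with compact support, let $A^M$ be its restriction to $M$, and put $A^\flat=e^{-k\phi}A^Me^{k\phi}$. This is a globally defined scalar differential operator in the $\delta_i$. For holomorphic sections $s,s'$ it satisfies
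\[
(A^Ms,s')_{h^k}=A^\flat\,(s,s')_{h^k}.
\]
Integrating by parts, we find that the projection of $A^Ms$ to $V_k$ is $T(G(A))s$. Here $G(A)$ is the transpose of $A^\flat$ applied to the function $1$.

The operator $(y^\alpha)^\flat$ is a polynomial in $\hbar$, divisible by $\hbar^{\lceil|\alpha|/2\rceil}$. So $G(A)$ is defined as a power series in $\hbar$ for every formal operator, and $G(A)=a_{0,0}|_M+O(\hbar)$. We use the same letter for an asymptotic sum of this series with the same support. The sign $\equiv$ denotes equality up to $O(k^{-\infty})$ in operator norm.

\begin{prop}\label{triangular}
Let $A$ be closed and supported over the interior of $[t_0,t_1]\subset I$. Put $G=G(A)$, $j_0=\lceil t_0k\rceil$ and $j_1=\lfloor t_1k\rfloor$. Then, uniformly for $j_0\le j\le j_1$,
\begin{equation}\label{tri}
(1-P_j)T(G)P_j\equiv0,\qquad(1-P_{j_0})T(G)\equiv0,\qquad T(G)P_{j_1}\equiv0 .
\end{equation}
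If $A$ is $\chi$-normalized, then also $\Pi_jT(G)\Pi_j\equiv\chi(j/k)\Pi_j$.
\end{prop}

\begin{proof}
In each chart discard the terms of weight $\ge N$, and patch the results with a partition of unity. This gives a finite operator $A_N$ such that $d''A_N$ has weight $\ge N-1$. Let $s\in\hV_j$ have unit norm, put $t=j/k$, and define
\[
\tilde s(x)=(A_Ns)\big(x,\max(t,H(x))\big),
\]
extended by zero where $H\ge t_1$. This section is Lipschitz, and it is $O(|\sigma|^j)$. At each point $x$ it is formed with $\eta=\delta(\phi+u_t)(x)$.

\emph{Step 1: a Cauchy estimate.} We claim that, with this $\eta$,
\begin{equation}\label{cauchy}
|y^\alpha s|\le Ck^{(n-|\alpha|)/2}e^{ku_t/2}.
\end{equation}
In a chart meeting $E$, write $s=z_1^jf$ and $\psi=\phi+u_t-t\log|z_1|^2$. In the other charts put $f=s$ and $\psi=\phi+u_t$. Then $\psi$ is uniformly $C^{1,1}$, and $|f|^2\le Ck^ne^{k\psi}$ by \eqref{decay}. Since $\hbar\delta_1z_1^j=tz_1^j$, the operator $y^\alpha$ acts on $f$ as $(\hbar\delta-\delta\psi(z))^\alpha$.

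Put $\ell(z')=\frac12\psi(z)+\partial\psi(z)\cdot(z'-z)$. The holomorphic function $e^{-k\ell}f$ is $O(k^{n/2})$ on the ball of radius $k^{-1/2}$ about $z$. Conjugation by $e^{k\ell}$ turns $\hbar\delta_i-\delta_i\psi(z)$ into $\hbar\delta_i+\delta_i\ell-\delta_i\ell(z)$. By Cauchy's inequalities, each such factor gains $k^{-1/2}$ on a slightly smaller ball. This proves \eqref{cauchy}.

\emph{Step 2: $\tilde s$ is close to $\hV_j$.} On either side of $S_t$, the form $\db\tilde s$ is a bounded combination of the components of $(d''A_N)s$. Hence
\begin{equation}\label{dbar}
|\db\tilde s|\le\epsilon_Ne^{ku_t/2},\qquad\epsilon_N=Ck^{(n+1-N)/2}.
\end{equation}
Lemma~\ref{horm} gives $\dist(\tilde s,\hV_j)\le C\epsilon_N$.

\emph{Step 3: $\tilde s$ is close to $A_N^Ms$.} The two agree outside $U_t$. Where $t_0\le H(x)<t$, their difference is $\int_{H(x)}^t(\partial_tA_N)s\,(x,t')\,dt'$. Here $\partial_tA_N$ has weight $\ge N-1$, and $|\eta(x,t')-\eta(x,t)|\le C(t-H(x))$. By \eqref{cauchy} and \eqref{quadratic}, the difference is at most
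\[
Ck^{n/2}\big(k^{-1/2}+t-H\big)^{N-1}e^{-\kappa k(t-H)^2/2}\le C\epsilon_N .
\]
Where $H<t_0$ we have $A_N^Ms=0$. There $\tilde s$ either vanishes or is exponentially small, by the assumption on the support of $A$.

Projecting to $V_k$ gives $\dist(T(G(A_N))s,\hV_j)\le C\epsilon_N$. Since $G-G(A_N)=O(k^{-N/2})$ and $N$ is arbitrary, the first relation in \eqref{tri} follows.

For the second, take any unit $s\in V_k$. The section $A_N^Ms$ is supported where $u_{j_0/k}=0$, and its $\db$ is $O(\epsilon_N)$ by the same Cauchy estimate. So Lemma~\ref{horm} applies. The third relation follows from \eqref{decay} and \eqref{quadratic}.

\emph{Step 4: the diagonal blocks.} Suppose that $A$ is $\chi$-normalized. Near $E$ put $v=(\tilde s-\chi(t)s)/z_1^j$, which is smooth. We claim that $v$ and $\db v$ vanish at all points of $E$. It suffices to check this for each local truncation, since the property survives patching.

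If $\alpha_1\ge1$, then $y^\alpha s/z_1^j$ vanishes on $E$, because both $\delta_1$ and $\delta_1\psi$ do. This gives $v=0$ on $E$. Next, by \eqref{connection}, the $\db$ of a local truncation is
\[
\sum_{|\alpha|+2l=N-1}\ \sum_i(\alpha_i+1)\,a_{\alpha+e_i,l}\,\db\eta_i\,\hbar^ly^\alpha .
\]
On $E$ the terms with $i>1$ vanish by normalization, and $\db\eta_1=0$ by \eqref{eta1}. This proves the claim.

By Step 1, the first derivatives of $\db v$ near $E$ are $O(k\epsilon_Ne^{k\psi/2})$. Use the mean value theorem where $|z_1|\le1/k$, and \eqref{dbar} elsewhere. This gives
\[
|\db(\tilde s-\chi(t)s)|\le Ck\epsilon_N|\sigma|e^{ku_t/2}.
\]
By Lemma~\ref{horm} with $\nu=1$, the section $\tilde s-\chi(t)s$ is within $Ck\epsilon_N$ of $\hV_{j+1}$. Together with Step 3, this proves the last assertion.
\end{proof}

\subsection{Making the operator self-adjoint}
Choose $[t_0,t_1]\subset I$ containing the support of $\chi$ in its interior. Lemma~\ref{lift} gives a closed $\chi$-normalized operator $A$ with principal symbol $\chi(t)$. We now modify $A$ so that $G(A)$ is real.

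Suppose that $\im G(A)=\hbar^mr+O(\hbar^{m+1})$ with $m\ge1$. Let $r_0$ be the mean of $r$ over the boundary of each leaf. The Schwarz integral formula gives $f\in C^\infty(Z)$, holomorphic on the leaves, with $f=0$ on $E\times I$ and $\im f=r-r_0$ on $M$. Subtract from $A$ a closed $0$-normalized operator with principal symbol $f$, multiplied by $\hbar^m$. We may thus assume that $r=r_0$.

We claim that now $r=0$. The blocks $\Pi_jT(G)\Pi_j$ are real scalars up to $O(k^{-\infty})$, so
\[
\|\Pi_jT(r)\Pi_j\|=O(\hbar)\qquad(j_0\le j\le j_1).
\]
On the other hand, $r$ extends to a function on $Z$ that is constant on leaves. It is therefore the principal symbol of a closed operator. So $T(r)$ satisfies \eqref{tri} with errors $O(\hbar)$. Being self-adjoint, it commutes with each of these $P_j$ up to $O(\hbar)$.

It follows that $\|T(r)\Pi\|=O(\hbar)$ for each member $\Pi$ of the resolution of the identity
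\begin{equation}\label{blocks}
1-P_{j_0},\ \Pi_{j_0},\ \dots,\ \Pi_{j_1-1},\ P_{j_1}.
\end{equation}
There are $O(k)$ members, so $\|T(r)\|^2\le\sum\|T(r)\Pi\|^2=O(1/k)$. By \eqref{berezin}, $r=0$.

By induction on $m$ we obtain a closed $\chi$-normalized operator $A$ with $G=G(A)$ real. By Proposition~\ref{triangular}, the operator $T(G)-\chi(\cN/k)$ is strictly triangular with respect to \eqref{blocks}, up to $O(k^{-\infty})$. It is also self-adjoint. Hence all its $O(k^2)$ blocks are $O(k^{-\infty})$, and $T(G)\equiv\chi(\cN/k)$.

\subsection{The subleading symbol}
It remains to compute $G_1$ and the flow of $H$. Write
\[
A=\chi(t)+\sum a_iy_i+\tfrac12\sum a_{ij}y_iy_j+\hbar a'+(\text{weight}\ge3),\qquad \Xi=\sum a_i\delta_i .
\]
Closedness gives
\begin{equation}\label{low}
\chi'(t)\,dt=\sum_i a_i\,d''\eta_i,\qquad d''a_i=\sum_j a_{ij}\,d''\eta_j .
\end{equation}
The first equation says that $\Xi\in\ker\omega_t$ and $\Xi\log|w|^2=\chi'(t)$. Thus $\Xi=\chi'(t)W$. Pulled back to $M$, where $\eta=\delta\phi$, the same equation says that $\Xi$ is the $(1,0)$-gradient of $\chi(H)$. So $W$ is the $(1,0)$-gradient of $H$ on $M$. The Hamiltonian field of $H$ is then $\pm i(W-\overline W)$, which is the asserted rotation.

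For fixed $t$, and off $E$, we have
\[
e^{-k(\phi+u_t)}Ae^{k(\phi+u_t)}=\chi(t)+\hbar(\Xi+a'')+O(\hbar^2),\qquad a''=a'+\tfrac12\sum a_{ij}\delta_i\eta_j .
\]
Hence $a''$ is independent of the chart. So is $b=a''-\frac12\Div\Xi$, where the divergence is taken with respect to $\omega^n$ at fixed $t$. Let $e^\lambda$ be the density of $\omega^n$ in the coframe dual to $\delta$. Then
\begin{equation}\label{b}
b=a'-\frac12\sum_i\Big(\delta_ia_i-\sum_ja_{ij}\delta_i\eta_j\Big)-\frac12\,\Xi\lambda .
\end{equation}

By \eqref{low}, the bracket in \eqref{b} is unchanged if $\delta_i$ is replaced by the derivative along $\partial Z$, namely $\delta_i+(\delta_iH)\partial_t$. The same computation on $M$ therefore gives the same function $b$. Taking the transpose of $A^\flat$, we obtain
\[
G_1=b-\tfrac12\Box\big(\chi(H)\big)\quad\text{on }M .
\]
In particular $b$ is real on $M$.

Next, apply $\delta_i$ to the second equation of \eqref{low} and contract with $\partial_{\bar w}$. This shows that the bracket in \eqref{b} is holomorphic on the leaves, as is $a'$. Near $E$, the function $\lambda-q\log|z_1|^2$ is smooth, and $-i\partial\db\lambda=\Ric$ off $E$. So $b$ is smooth on $Z$. By normalization, $a'$ and the bracket vanish on $E$, and there $b=-\frac12q\chi'(t)$.

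On each leaf let $v$ solve $i\partial\db v=\Ric$ with zero boundary values. By Poisson's formula, $Wv=\beta$ on the boundary. The function $b-\frac12\chi'(t)(Wv-q)$ is holomorphic on the leaf, real on its boundary and zero at its centre. So it vanishes identically. This gives the formula for $G_1$ and completes the proof of Theorem~\ref{toeplitz}.\qed

\section{Proof of Theorem~\ref{main}}\label{s4}

\subsection{The pointwise expansion}
The estimate on $U_t$ follows from \eqref{decay} and \eqref{quadratic}. If $H(x)\ge t+\epsilon$, multiply $e_x$ by a cut-off supported in $D_t$ and equal to $1$ on a fixed ball about $x$. Lemma~\ref{horm} gives $\dist(e_x,\hV_{tk})=O(k^{-\infty})$, which is the estimate on $D_t$. Both estimates are uniform when $|H(x)-t|\ge\epsilon$.

Now let $x$ range over a compact set $K\subset M$. Choose $\chi\in C_c^\infty(I)$ with $\chi(t)=t$ on an open interval containing $H(K)$. By the two estimates just proved, the spectral measure of $\cN/k$ in the state $e_x$ lies in that interval, up to $O(k^{-\infty})$. Theorem~\ref{toeplitz} and \eqref{propagator} therefore give
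\[
\varphi_k(\theta):=\langle e^{i\theta\cN}e_x,e_x\rangle=F(\theta,x)^ka(\theta,x,k)+O(k^{-\infty}),
\]
together with derivatives in $\theta$. The flow has least period $2\pi$, so $|F|<1$ for $0<|\theta|\le\pi$.

By Lemma~\ref{gauss}, $e^{-iu\sqrt kH}\varphi_k(u/\sqrt k)\to e^{-u^2|dH|_g^2/4}$ for each real $u$. This forces
\[
\log F=i\theta H-\tfrac14\theta^2|dH|_g^2+O(\theta^3).
\]
In particular $|F|\le e^{-\kappa\theta^2}$ on $[-\pi,\pi]$.

The spectrum of $\cN$ consists of integers, so Fourier inversion gives
\begin{equation}\label{inversion}
\frac{\hr_{tk}(x)}{\rho_k(x)}=\frac12+\frac1{2\pi}\,\mathrm{p.v.}\!\int_{-\pi}^\pi\frac{e^{-itk\theta}\varphi_k(\theta)}{1-e^{-i\theta}}\,d\theta .
\end{equation}
Put $\theta=u/\sqrt k$. Taylor's formula gives
\[
\frac{i\theta\,e^{-iu\sqrt kH}\varphi_k(\theta)}{1-e^{-i\theta}}=e^{-u^2|dH|_g^2/4}\Big(1+\sum_{m=1}^{N-1}k^{-m/2}q_m(x,u)\Big)+O\big(k^{-N/2}|u|e^{-\kappa u^2}+k^{-\infty}|u|\big).
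\]
The $q_m$ are polynomials in $u$ with smooth coefficients. They vanish at $u=0$, as does the remainder, because $\varphi_k(0)=1$.

Multiply by $e^{iu\sqrt k(H-t)}/(iu)$ and integrate in $u$. The leading term in \eqref{inversion} is then $\Erf(\xi)$. The other terms are Fourier transforms of Gaussians times polynomials. This proves \eqref{pointwise}.

\subsection{The distributional expansion}
By a partition of unity, part (i) and \eqref{tyz}, we may assume that $f$ is supported in a fixed compact subset of $M$. Insert \eqref{pointwise} into $\langle\hr_{tk}-\rho_k1_{D_t},f\rangle$. Use $H$ as a coordinate, substitute $H=t+y/\sqrt k$, and expand in $k^{-1/2}$. All the integrands have Gaussian decay in $y$. We obtain
\[
\langle\hr_{tk},f\rangle\sim\Big(\frac k{2\pi}\Big)^n\sum_{m\ge0}k^{-m/2}b_m(t),\qquad b_0(t)=\int_{D_t}f,
\]
locally uniformly in $t\in I$, with remainders controlled by $C^{N'}$-norms of $f$. Each $b_m$ is smooth in $t$, is a distribution in $f$, and vanishes for $t$ near the upper end of $I$.

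To identify the coefficients, take any real $\chi\in C_c^\infty(I)$ and sum by parts:
\[
\chi(\cN/k)=\sum_j\big(\chi(j/k)-\chi((j-1)/k)\big)P_j .
\]
Pair the diagonal kernel of each side with $f$. A Riemann sum of a smooth compactly supported function equals its integral up to $O(k^{-\infty})$. So the right side gives $(k/2\pi)^n$ times
\begin{equation}\label{rhs}
\int_I\Big(\chi'-\frac{\chi''}{2k}+\cdots\Big)\big(b_0+k^{-1/2}b_1+k^{-1}b_2+\cdots\big)\,dt .
\end{equation}
By Theorem~\ref{toeplitz}, \eqref{berezin} and \eqref{tyz}, the left side gives $(k/2\pi)^n$ times a series in \emph{integer} powers of $k^{-1}$, beginning
\begin{equation}\label{lhs}
\int_X\chi(H)f+\frac1{2k}\int_X\Big(\chi(H)(s_gf+\Box f)+\chi'(H)(\beta-q)f\Big).
\end{equation}

By induction, $\int\chi'b_m=0$ for every odd $m$ and every $\chi$. So these $b_m$ are constant, and hence zero.

Now compare the coefficients of $k^{-1}$ in \eqref{rhs} and \eqref{lhs}. We use $b_0'=-\int_{S_t}f\,d\sigma_t$, and the identity $\int_X\chi(H)f_1=\int_I\chi'(t)\int_{D_t}f_1\,dt$ for any function $f_1$. The result is
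\[
2b_2(t)=\int_{D_t}(s_gf+\Box f)+\int_{S_t}(1+\beta-q)f\,d\sigma_t .
\]
There is no constant of integration, since both sides vanish near the upper end of $I$. Finally, the divergence theorem gives
\[
\int_{D_t}\Box f=-\frac12\int_{S_t}\langle df,dH\rangle_g\,d\sigma_t=-\frac12\frac d{dt}\int_{S_t}f|dH|_g^2\,d\sigma_t+\int_{S_t}f\,\Box H\,d\sigma_t .
\]
This proves \eqref{distr} and \eqref{ahat}.\qed

\begin{rmk}\label{toric}
For toric data, $W$ is a holomorphic vector field and is the $(1,0)$-gradient of $H$ throughout $\{H<\ve(Y)\}$. Then $\Box H=\Div W$ equals $q$ on $Y$, and $\Box H-W\lambda$ is holomorphic. With $v$ as in \S\ref{s3}, the function $Wv+\Box H-q$ is thus holomorphic on each leaf, real on its boundary and zero at its centre. Hence $\beta+\Box H-q=0$.
\end{rmk}

\section{The whole Seshadri range}\label{s5}

\subsection{Comparison with a Toeplitz operator}
Fix $c$, $H_c$ and $\Phi$ as in \S\ref{ray}, and put $\cN_c=\min(\cN,ck)$.

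\begin{prop}\label{compare}
There is a constant $C_0$ such that, for large $k$, the operator $R=\cN_c-kT(H_c)+C_0$ satisfies
\begin{equation}\label{three}
R\ge0,\qquad\langle\cN_ce_x,e_x\rangle\le kH_c(x)+C,\qquad\|R\|\le C\sqrt{k\log k}.
\end{equation}
Consequently
\begin{equation}\label{Rdiag}
0\le\langle Re_x,e_x\rangle\le C+k\big(H_c(x)-\langle T(H_c)e_x,e_x\rangle\big),\qquad \tr R\le Ck^n .
\end{equation}
\end{prop}

\begin{proof}
\emph{The first inequality.} Choose $k_0$ with $k_0\omega+\Ric>0$, and put
\[
\|s\|_r^2=\int_X|s|^2e^{-(k-k_0)\Phi(\cdot,r)}.
\]
This is the $L^2$ norm on $H^0(K_X\otimes(L^k\otimes K_X^{-1}))$ defined by a continuous metric whose curvature is semipositive jointly in $(x,\zeta)$, where $r=\re\zeta$. Berndtsson's theorem \cite{B1}, extended to continuous metrics by regularization, says the following. For every holomorphic family $\ell(\zeta)$ of linear forms on $V_k$, the logarithm of the dual norm of $\ell(\zeta)$ is subharmonic.

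On the set $\{d_Y^2\le e^{-r}\}$ we have $\Phi\le C$. Cauchy's inequalities on that set bound the normal Taylor coefficients of $s$ of order $i$ by $C_ke^{r(i+q)/2}\|s\|_r$. Now $\Pi_js$ is a linear function of the coefficients of order $\le j$. Hence $\|\Pi_js\|\le C_ke^{r(j+q)/2}\|s\|_r$. Also $\|s\|\le e^{ckr/2}\|s\|_r$ by \eqref{Phi}. With $B=\cN_c+q$, these give
\begin{equation}\label{crude}
\|e^{-rB/2}s\|\le C_k\|s\|_r\qquad(r\ge0).
\end{equation}

Apply Berndtsson's theorem to $\ell(\zeta)=\ell\circ e^{-\zeta B/2}$. The resulting subharmonic function on the half-plane is bounded above by \eqref{crude}, and equals $\log\|\ell\|$ on the boundary. By the Phragm\'en--Lindel\"of principle, \eqref{crude} holds with $C_k=1$. There is equality at $r=0$. Differentiating there gives $(k-k_0)T(H_c)\le\cN_c+q$. So $R\ge0$ with $C_0=q+k_0c$.

\emph{The second inequality.} The function $k^{-1}\log\big(e^{r\cN_c}(x,x)/\max\rho_k\big)$ is $\omega$-plurisubharmonic in $(x,\zeta)$, and is non-positive at $r=0$. Since $\Pi_j(x,x)\le C_kd_Y^{2j}$, it is at most $c\log(1+e^rd_Y^2)+O(1)$. By the maximality of $\Phi$,
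\begin{equation}\label{mgf}
e^{r\cN_c}(x,x)\le(\max\rho_k)\,e^{k\Phi(x,r)}.
\end{equation}
Take $r=1/k$. Jensen's inequality, \eqref{tyz} and \eqref{Phi} give
\[
k^{-1}\langle\cN_ce_x,e_x\rangle\le\log\frac{\max\rho_k}{\rho_k(x)}+k\Phi(x,1/k)\le H_c(x)+\frac Ck .
\]

\emph{The third inequality.} By the Cauchy--Schwarz inequality and \eqref{mgf},
\[
|s|^2e^{-k\Phi}\le Ck^n\langle e^{-r\cN_c}s,s\rangle .
\]
Integration gives $T(e^{-k\Phi})\le Ck^ne^{-r\cN_c}$. The logarithm is operator concave and operator monotone, so
\[
-kT(\Phi)\le\log T(e^{-k\Phi})\le\log(Ck^n)-r\cN_c .
\]
By \eqref{Phi}, it follows that $\cN_c\le kT(H_c)+Ckr+Cr^{-1}\log k$. Take $r=\sqrt{(\log k)/k}$.

The first part of \eqref{Rdiag} is immediate from \eqref{three}. The second follows by integrating the first against $\rho_k$, since $\tr T(H_c)=\int H_c\rho_k$.
\end{proof}

\subsection{Proof of Theorem~\ref{whole}}
(i) By \eqref{decay}, \eqref{quadratic} and the bounded density of the push-forward of the volume by $H$,
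\[
\int_{U_t}\hr_{tk}\le Ck^n\int_{U_t}e^{-\kappa k(t-H)^2}\le Ck^{n-1/2}.
\]
Kawamata--Viehweg vanishing and Riemann--Roch on $\tX$ give $\dim\hV_{tk}=k^n(L-tE)^n/n!+O(k^{n-1})$, uniformly for $t\le c$. By \eqref{volume} and \eqref{tyz}, this equals $\int_{D_t}\rho_k+O(k^{n-1})$. Hence
\[
\int_{D_t}(\rho_k-\hr_{tk})=\int_{U_t}\hr_{tk}+O(k^{n-1})=O(k^{n-1/2}).
\]
The integrand on the left is non-negative, so (i) follows.

(ii) We have $\int_0^c\hr_{tk}\,dt=k^{-1}\cN_c(x,x)$ and $\int_0^c1_{D_t}\,dt=H_c$. By the second inequality in \eqref{three}, the function $\rho_k(H_c+C/k)-k^{-1}\cN_c(x,x)$ is non-negative. By the first, its integral is $O(k^{n-1})$. This proves (ii).

(iii) Let $x$ be good, with exponent $\alpha\le1$, and choose a rational $c$ with $H(x)<c<\ve(Y)$. There is a smooth $f$ with $|H_c-f|\le Cd(x,\cdot)^{1+\alpha}$. By \eqref{Rdiag}, \eqref{berezin} and the decay of the Bergman kernel,
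\[
\langle Re_y,e_y\rangle\le Ck^{(1-\alpha)/2}\big(1+\sqrt k\,d(x,y)\big)^2 .
\]
Since $R\ge0$, we have $\|Re_y\|^2\le\|R\|\langle Re_y,e_y\rangle$. So \eqref{three} gives
\begin{equation}\label{small}
\|Re_y\|\le o(\sqrt k)\big(1+\sqrt k\,d(x,y)\big),
\end{equation}
uniformly in $y$.

Put $e=e_{x_k}$ and
\[
B=\sqrt k\,\big(T(H_c)-H(x_k)\big),\qquad B'=\sqrt k\,\big(\cN_c/k-H(x_k)\big).
\]
For $s\in V_k$, the reproducing formula gives $\|Rs\|\le\int|s(y)|\,\rho_k(y)^{1/2}\|Re_y\|$. With \eqref{small} and Lemma~\ref{gauss}, this shows that $\|(B'-B)p(B)e\|\to0$ for every polynomial $p$.

Let $\gamma$ be the Gaussian law of Lemma~\ref{gauss}, and let $z\in\bC\setminus\bR$. Then
\[
\limsup_{k\to\infty}\|(B'-z)^{-1}e-p(B)e\|\le|\im z|^{-1}\,\|1-(y-z)p(y)\|_{L^2(\gamma)} .
\]
Polynomials are dense in $L^2((1+y^2)\gamma)$, so the right side can be made arbitrarily small. Hence
\[
\langle(B'-z)^{-1}e,e\rangle\longrightarrow\int(y-z)^{-1}d\gamma(y).
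\]
So the spectral measure of $B'$ in the state $e$ converges weakly to $\gamma$. As $dH(x)\ne0$, the law $\gamma$ has no atoms, and the distribution functions converge uniformly.

For $t\le c$, the ratio $\hr_{tk}(x_k)/\rho_k(x_k)$ is the mass this spectral measure gives to $[\sqrt k(t-H(x_k)),\infty)$. For $t\ge c$, both terms in (iii) tend to zero uniformly, by monotonicity in $t$. This proves the limit formula.

It remains to show that good points are generic. Multiply the first part of \eqref{Rdiag} by $f\rho_k$, with $f\ge0$ smooth, and integrate. We have
\[
\int f\rho_k\langle T(H_c)e_x,e_x\rangle=\tr\big(T(f)T(H_c)\big)=\int H_c\rho_k\langle T(f)e_x,e_x\rangle .
\]
Using \eqref{berezin} and letting $k\to\infty$, we get $\int H_c\,\Box f\le C\int f$. Thus $\Box H_c$ is a measure.

Measures lie in $W^{-1/4,p}$ for some $p>1$. Elliptic regularity then gives $dH_c\in W^{1/2,1}$. Hence, for almost every $x$, the mean of $|dH_c-dH_c(x)|$ over the ball of radius $r$ about $x$, taken in a chart, is $O(r^{1/2})$. Since $dH_c$ is bounded, the corresponding $L^{4n}$ mean is $O(r^{1/(8n)})$. By Morrey's inequality, almost every point of $\{H<c\}$ is good, with $\alpha=1/(8n)$.

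Finally, let $N$ be the set of points of $\{H<c\}$ that are critical or not good. The coarea formula gives $\int\mathcal H^{2n-1}(S_t\cap N)\,dt=\int_N|dH|_g=0$. This completes the proof.\qed

\section{An oscillating second coefficient}\label{s6}

We prove Theorem~\ref{counter}, first with $X=\bP^1$ and $Y=\{\infty\}$.

\subsection{The metric}
Fix $R\ge20$. Put $\zeta_1=z$, $\zeta_2=z-R$, $\alpha_1=\frac13$, $\alpha_2=\frac23$ and $\Omega_i=\{|\zeta_i|\le2\}$. Define
\[
\Gamma(\zeta)=\begin{cases}|\zeta|^2-1,&|\zeta|\le1,\\ \log|\zeta|^2,&|\zeta|\ge1,\end{cases}
\qquad\gamma(\zeta)=|\zeta|^2-1-\Gamma(\zeta),\qquad\psi=\alpha_1\Gamma(\zeta_1)+\alpha_2\Gamma(\zeta_2).
\]
For a large integer $A$, consider the strictly subharmonic function
\[
v_\infty=A\log\frac{1+|\zeta_1\zeta_2|^2}{9R^2}+\log(1+|z|^2).
\]
We can choose $A$ so that $v_\infty\le-1$ on $\Omega_1\cup\Omega_2$, and $v_\infty\ge\gamma(5)+1$ where $\min|\zeta_i|\ge4$.

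On $|\zeta_i|<5$, let $v$ be a regularized maximum of $\alpha_i\gamma(\zeta_i)$ and $v_\infty$, equal to the ordinary maximum where they differ by at least $1$. Elsewhere let $v=v_\infty$. Then $\phi=\psi+v$ defines a smooth positive metric on $\mathcal O(2A+2)$. On $\Omega_i$, writing $i'$ for the other index,
\begin{equation}\label{wells}
\phi=\alpha_i(|\zeta_i|^2-1)+\alpha_{i'}\log|\zeta_{i'}|^2 .
\end{equation}
Outside $\Omega_1\cup\Omega_2$ we have $\phi-\psi\ge\kappa>0$.

Take $t=2A+1$, which is less than $\ve(Y)=2A+2$. Then $\hV_{tk}$ is the space of polynomials of degree at most $k$. The maximum principle gives $u_t=\psi-\phi$. So $U_t$ is the complement of the two discs $\{|\zeta_i|\le1\}$, which have areas $2\pi\alpha_i$.

\subsection{The mass near each disc}
Suppose that $3\nmid k$. Put $m_i=\lceil k\alpha_i\rceil$ and $\theta_i=m_i-k\alpha_i$. Then $\theta_i\in\{\frac13,\frac23\}$, $\theta_1+\theta_2=1$ and $m_1+m_2=k+1$.

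Let $W_1\subset\hV_{tk}$ be spanned by the polynomials $p_l=\zeta_1^{m_1-l}\zeta_2^{m_2}$ for $1\le l\le m_1$, and let $\rho_{W_1}$ be its density function. Below, $C$ and $\kappa_0$ are absolute constants.

By \eqref{wells}, the $L^2$ norm on $W_1$ dominates the norm
\[
\|p\|_*^2=(R-2)^{2\theta_2}\int_{1\le|\zeta_1|\le2}\big|p/\zeta_2^{m_2}\big|^2e^{-k\alpha_1(|\zeta_1|^2-1)}\,\omega .
\]
The $p_l$ are orthogonal for this norm, so $\rho_{W_1}\le\sum_l|p_l|^2e^{-k\phi}/\|p_l\|_*^2$. Laplace's method at the unit circles gives
\[
\|p_l\|_*^2\ge\kappa_0R^{2\theta_2}4^{-l}k^{-1/2},\qquad
\int_{\Omega_2}|p_l|^2e^{-k\phi}\le C(R-2)^{2(\theta_1-l)}k^{-1/2}.
\]
Summing over $l\ge1$, we find
\[
\int_{\Omega_2}\rho_{W_1}\le CR^{2\theta_1-2-2\theta_2}=CR^{-4\theta_2}\le CR^{-4/3}.
\]
Outside $\Omega_1\cup\Omega_2$ we have $|\zeta_1|\ge2$ and
\[
|p_l|^2e^{-k\phi}=|\zeta_1|^{2(\theta_1-l)}|\zeta_2|^{2\theta_2}e^{-k(\phi-\psi)} .
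\]
So $\rho_{W_1}$ is exponentially small there. Since $\hr_{tk}\ge\rho_{W_1}$ and $\int\rho_{W_1}=m_1$, we conclude that
\[
\int_{\Omega_i}\hr_{tk}\ge m_i-CR^{-4/3}-o(1)
\]
for $i=1$. The same argument with the indices exchanged gives it for $i=2$.

Let $f$ be smooth, with $0\le f\le1$, $f=1$ on $\Omega_1$ and $f=0$ on $\Omega_2$. The total mass of $\hr_{tk}$ is $m_1+m_2$. So the two lower bounds give
\[
\Big|\langle\hr_{tk},f\rangle-\frac k{2\pi}\int_{D_t}f-\theta_1\Big|\le CR^{-4/3}+o(1).
\]
Now $\theta_1=\frac23$ if $k\equiv1$ and $\theta_1=\frac13$ if $k\equiv2$ modulo $3$. Once $R$ is so large that $CR^{-4/3}<\frac16$, there is no limit.

In dimension $n$, take the product with any polarized manifold $X'$ of dimension $n-1$, and put $Y=\{\infty\}\times X'$. The envelope $u_t$ is pulled back from $\bP^1$. The partial density function is the product of the one above with the density function of $X'$. Testing against the pull-back of $f$ gives the same oscillation in the coefficient of $k^{n-1}$.\qed

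\end{document}
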